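\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathrm e}
\newcommand{\pa}{\partial}
\newcommand{\Lg}{\mathsf L}
\newcommand{\bu}{\mathbf u}
\newcommand{\bff}{\mathbf f}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Couette flow in large channels]{The stability threshold of 3D Couette flow in large channels is $\nu^{3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

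\begin{abstract}
We determine the stability threshold exponent of three-dimensional Couette flow between no-slip walls, uniformly in the two horizontal periods. Perturbations are measured by a Wiener norm, which records amplitude and does not depend on the size of the box. In every box, perturbations of size $c\nu^{3/2}\log^{-3/2}(\ee/\nu)$ remain small and decay. For every $\gamma<3/2$, there are smooth perturbations of size $\nu^\gamma$, in sufficiently large boxes, that grow to order one. Thus the exponent $1$, known for a fixed box, is replaced by $3/2$ in an extended channel. The instability has three stages. Rolls and their streaks create a mean flux, incompressibility turns this flux into a spanwise flow inside an oblique band, and the spanwise flow amplifies new rolls. The proof combines an extrapolation to imaginary wave numbers with the instability of plane Poiseuille flow. The stability bound uses a Fourier weight that distinguishes waves before and after their Orr time.
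\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and previous results}

Let
\[
 \Omega=(\R/L_1\Z)_x\times(-1,1)_y\times(\R/L_3\Z)_z ,
\]
and let $0<\nu\le1$ be the viscosity. A perturbation $u=(u^1,u^2,u^3)$ of the Couette flow $(y,0,0)$ solves
\begin{equation}\label{eq:pert}
 \pa_tu-\nu\Delta u+y\pa_xu+u^2e_1+u\cdot\nabla u+\nabla p=0,\qquad
 \nabla\cdot u=0,\qquad u|_{y=\pm1}=0 .
\end{equation}
The pressure is periodic, so the walls are the only source of motion. The threshold problem asks for which $\gamma$ all perturbations of size $\nu^\gamma$ stay small. The periods $L_1,L_3$ are not part of the physical problem, and we look for an answer that does not depend on them. Three effects are involved.

\emph{Mixing.} A wave with streamwise frequency $k\neq0$ is tilted by the shear. Its wall-normal frequency is $\eta-kt$, and its wall-normal velocity is largest at the Orr time $t=\eta/k$. Viscosity removes the wave on the time scale $(\nu k^2)^{-1/3}$ when $|k|\gg\nu$.

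\emph{Lift-up.} A flow independent of $x$ is not mixed. Its transverse part $(u^2,u^3)$, the roll, forces its streamwise part $u^1$, the streak \cite{EP}. A roll of size $\varepsilon$ makes a streak of size $\varepsilon/\nu$. This is the origin of the exponent $1$.

\emph{Large-scale flow.} A roll and its streak carry a Reynolds stress of size $\varepsilon^2/\nu$. In a time $1/\nu$ this stress produces a mean streamwise flux of size $\varepsilon^2/\nu^2$. Between walls, the horizontal flux $\int(u^1,u^3)\,dy$ is divergence free. If the intensity of the rolls varies slowly in an oblique direction, a spanwise flux of the same size must therefore appear. The Reynolds number of this spanwise flow is
\begin{equation}\label{eq:heuristic}
 \varepsilon^2/\nu^3 ,
\end{equation}
which is large as soon as $\varepsilon\gg\nu^{3/2}$. Large-scale flows of this kind are known around turbulent spots \cite{LM} and along oblique laminar--turbulent interfaces \cite{DS}. We use them at amplitudes far below those of turbulence.

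Romanov \cite{Rom} proved that Couette flow is spectrally stable for every $\nu$. Trefethen, Trefethen, Reddy and Driscoll \cite{TTRD} conjectured that nonlinear feedback on transient growth makes the threshold amplitude smaller than $\nu$ by a power. Bounds based on resolvent estimates were given in \cite{KLH}. The asymptotic analysis of Chapman \cite{Cha} gave the exponent $1$ for Couette flow.

The rigorous theory has supported the exponent $1$. On $\mathbb T\times\R\times\mathbb T$, Bedrossian, Germain and Masmoudi proved stability at size $c\nu$ for Gevrey data \cite{BGM20} and at size $c\nu^{3/2}$ for Sobolev data \cite{BGM17}. Wei and Zhang \cite{WZ} reached $c\nu$ in $H^2$. Chen, Wei and Zhang \cite{CWZ} proved the same bound for \eqref{eq:pert} with $L_1=L_3=2\pi$, building on the two-dimensional work \cite{CLWZ}. Chen, Yang and Yu \cite{CYY} recently removed the spanwise period. They obtained the bound $c\nu$ on $\mathbb T\times\R^2$ for finite-energy data satisfying a low-frequency condition. Long streamwise waves between no-slip walls are treated in two dimensions in \cite{CLM}.

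The results of \cite{BGM20,BGM17,WZ,CWZ,CYY} fix the streamwise period. They therefore exclude the slow oblique modulations behind \eqref{eq:heuristic}. We show that these modulations change the exponent.

\subsection{Main results}

A Sobolev norm on $\Omega$ grows with the area occupied by the perturbation. To measure amplitude, write $u=\sum_\xi\widehat u(\xi,y)\ee^{i(kx+\ell z)}$ with $\xi=(k,\ell)$, and set
\[
 \|u\|_{A^N}:=\sum_\xi\sum_{j=0}^N(1+|\xi|)^{N-j}\|\pa_y^j\widehat u(\xi,\cdot)\|_{L^2(-1,1)} .
\]
This norm controls the $C^{N-1}$ norm. It is unchanged when a periodic field is viewed in a larger box. In a fixed box, $H^{N+2}\subset A^N\subset H^N$. We call a datum \emph{admissible} if it is real, smooth, divergence free and zero on the walls. We write $\Lg:=\log(\ee/\nu)$.

The first theorem is a stability bound that holds in all boxes.

\begin{Thm}\label{thm:stab}
There are absolute constants $c_*,c_0,C>0$ with the following property. Let $0<\nu\le1$ and $L_1,L_3>0$. If $u_{\rm in}$ is admissible and
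\[
 \varepsilon:=\|u_{\rm in}\|_{A^2}\le c_*\nu^{3/2}\Lg^{-3/2},
\]
then \eqref{eq:pert} has a unique global strong solution, and
\begin{equation}\label{eq:stab}
 \|u(t)\|_{L^\infty}\le C\Lg^{1/2}\,\frac{\varepsilon}{\nu}\,\ee^{-c_0\nu t},\qquad t\ge0 .
\end{equation}
\end{Thm}

The second theorem shows that the exponent cannot be lowered, however smooth the data are.

\begin{Thm}\label{thm:inst}
Let $\gamma<3/2$ and $N\ge2$. There are $c,C,\nu_0>0$ such that, for every $0<\nu\le\nu_0$, there exist a box with $L_1=L_3$, an admissible datum with
\[
 \|u_{\rm in}\|_{A^N}\le\nu^\gamma ,
\]
and a time $t_*\le C\nu^{-1}\log(1/\nu)$ at which every Leray--Hopf solution of \eqref{eq:pert} satisfies
\[
 \|u^1(t_*)\|_{L^\infty}\ge c .
\]
\end{Thm}

\begin{Rem}
For $1<\gamma<3/2$, lift-up alone gives a streak of size $\nu^{\gamma-1}\to0$. The growth in Theorem \ref{thm:inst} is thus a nonlinear feedback of the type anticipated in \cite{TTRD}. By \cite{CWZ}, it cannot occur in the box $L_1=L_3=2\pi$.
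\end{Rem}

\begin{Rem}
The box in Theorem \ref{thm:inst} depends on $\nu$. It is obtained by a limiting argument, and we give no bound for its size. The conclusion is the appearance of streaks of order one in an oblique band. Their later evolution is not studied.
\end{Rem}

Call $\gamma$ \emph{uniformly stable in $A^N$} if $\sup\|u(t)\|_{L^\infty}\to0$ as $\nu\to0$. The supremum is over all boxes, all times and all Leray--Hopf solutions with admissible data satisfying $\|u_{\rm in}\|_{A^N}\le\nu^\gamma$.

\begin{Cor}\label{cor}
For every $N\ge2$, each $\gamma>3/2$ is uniformly stable in $A^N$, and no $\gamma<3/2$ is.
\end{Cor}

\subsection{Main ideas of the proof}

\emph{An oblique band.} We fill the channel with weak rolls, except in a wide band around the plane $x+z=0$. The rolls produce a streamwise flux $Q(t)$, which must cross the band. Inside the band there are no rolls to drive it, so it is driven by a pressure gradient in the direction $(1,0,1)$. If $Q\approx\frac43M\nu$, the spanwise velocity in the band approaches the Poiseuille profile $M\nu(1-y^2)$. For large $M$ this profile is unstable \cite{GGN}. Its unstable waves do not depend on $x$, so they are rolls for the Couette flow. When they reach size $\nu$, their streaks have order one.

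\emph{A steady flux from decaying rolls.} The new rolls must grow by a factor $\nu^{-1/2}$. This takes $T=\theta\log(1/\nu)$ viscous time units, with $\theta$ small when $M$ is large. The driving rolls decay in one such unit. We find an \emph{imaginary} spanwise wave number at which an explicit roll produces a flux with a nonzero limit. Lagrange interpolation reproduces this flux on $[0,T]$ from $O(T)$ real wave numbers. The cost in amplitude is $\ee^{CT}=\nu^{-C\theta}$.

\emph{Two weights for stability.} We multiply each horizontal Fourier mode with $|\xi|\le1$ by about $(\nu+|\xi|)^{1/2}$. This divides the gain \eqref{eq:heuristic} equally between the creation of a large-scale flow and its action on the streaks. A second weight, in the wall-normal frequency, discounts waves that have passed their Orr time. Such one-sided weights are familiar from scattering theory; see \cite[Appendix E]{DZ}. Here they allow streaks of size $o(\nu^{1/2}/\Lg)$ to be treated as perturbations.

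Section \ref{sec:frame} states five propositions and deduces the main results. The flux is constructed in Section \ref{sec:flux}, and the instability in the band is proved in Section \ref{sec:cross}. Sections \ref{sec:nonlin} and \ref{sec:lin} contain the nonlinear and linear estimates for Theorem \ref{thm:stab}. Appendix \ref{app} treats the local theory and the construction of the band.

\section{Energy framework and proof of the main results}\label{sec:frame}

\subsection{Notation and auxiliary equations}

\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em,itemsep=0.5\baselineskip]
\item \emph{Frequency parameters.} For $\xi=(k,\ell)$ put $\alpha=|\xi|$, $\kappa=1+\alpha$, $\delta=(\nu/|k|)^{1/3}\in(0,\infty]$, and
\[
 H=\frac{|k|}\kappa+\nu\kappa^2,\quad h=\min(1,H),\quad
 d=\Big(\frac{\nu\kappa^2}{H}\Big)^{1/3},\quad
 r=\Big(\nu+\frac\alpha\kappa\Big)^{1/2},\quad \beta=\frac h{r^2}.
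\]
Directly from the definitions,
\begin{equation}\label{eq:param}
 \nu\le h\lesssim r^2\lesssim1,\quad |k|\le\kappa h,\quad \alpha\le\kappa r^2,\quad
 |k|\lesssim\beta\alpha,\quad \beta\alpha\le\kappa h,\quad
 d^{-1}\simeq1+\frac1{\kappa\delta}\lesssim\nu^{-1/3}.
\end{equation}
Implicit constants in the stability argument are absolute.

\item \emph{Norms in $y$.} Let $\|g\|_{H^1_\kappa}=\|g'\|_{L^2}+\kappa\|g\|_{L^2}$. Functions on $(-1,1)$ are extended by zero, and $\widehat g(\eta)=\int\ee^{-i\eta y}g\,dy$. We let $m=m_\xi$ be the Fourier multiplier
\begin{equation}\label{eq:m}
 m_\xi(\eta)=\Big(1+\frac{\min\{(\eta\operatorname{sgn}k)_-,\,\delta^{-1}\}}{\kappa}\Big)^{-1/2},
 \qquad d^{1/2}\lesssim m_\xi\le1 ,
\end{equation}
where $s_\pm=\max(\pm s,0)$.

\item \emph{The forced linear equation.} Consider one Fourier mode of
\begin{equation}\label{eq:lin}
 \pa_tu-\nu\Delta u+y\pa_xu+u^2e_1+\nabla p=f,\qquad\nabla\cdot u=0,\qquad u|_{y=\pm1}=0 .
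\end{equation}
We omit the hats on horizontal Fourier coefficients. For $\xi\ne0$ set
\[
 u^2=-i\alpha\varphi,\qquad \varphi'=\frac{ku^1+\ell u^3}\alpha,\qquad
 \psi=\frac{\ell u^1-ku^3}\alpha,\qquad \omega=\varphi''-\alpha^2\varphi .
\]
Define $f_\parallel,f_\perp$ from $f$ by the formulas for $\varphi',\psi$. With $D=\pa_t+iky-\nu(\pa_y^2-\alpha^2)$,
\begin{equation}\label{eq:OS}
 D\omega=f_\parallel'-i\alpha f^2,\qquad D\psi=f_\perp+i\ell\varphi,\qquad
 \varphi=\varphi'=\psi=0\ \text{ at }y=\pm1 .
\end{equation}
For $\xi=0$ we set $\varphi=0$; then $u^2=0$, and $u^1,u^3$ solve heat equations.

\item \emph{The cell problem.} The instability is built from flows $U=(a,b)$, $b=(b^2,b^3)$, on a cell $(-1,1)_y\times(\R/\Lambda\Z)_z$. Let $\av\cdot$ be the mean over the cell. Given a flux $Q(t)$, the cell problem is
\begin{equation}\label{eq:cell}
\begin{gathered}
 \pa_ta+b\cdot\nabla a+b^2-\nu\Delta a=G(t),\qquad
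 \pa_tb+b\cdot\nabla b-\nu\Delta b+\nabla P=G(t)e_3,\\
 \nabla\cdot b=0,\qquad U|_{y=\pm1}=0,\qquad \av{a+b^3}=Q(t).
\end{gathered}
\end{equation}
The unknown $G$ is the multiplier of the flux constraint. By Lemma \ref{lem:cell}, the problem has a unique global strong solution. A cell solution is \emph{free} if $G=0$. The free solutions are the $x$-independent solutions of \eqref{eq:pert}. A \emph{cell datum} is an admissible $x$-independent field that is a trigonometric polynomial in $z$ and satisfies $\av{a+b^3}=0$.
\end{enumerate}

\subsection{Energy functionals}

Fix a small absolute constant $c_0>0$. In the stability argument, all space-time norms are taken over $[0,T]$ and include the weight $\ee^{c_0\nu t}$. For each mode define
\[
 \bu=(\beta u^1,\,u^3,\,\kappa\varphi,\,\varphi'),\qquad
 \bff=\Big(\beta f^1,\,\frac\alpha\kappa f^2,\,f^3\Big),
\]
and
\begin{equation}\label{eq:Z}
\begin{aligned}
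 X(\xi):={}&H^{1/2}\big(\|m\bu\|_{L^2L^2}+\|\varphi\|_{L^2H^1_\kappa}\big)
 +\|\bu\|_{L^\infty L^2}\\
 &+\nu^{1/2}\|\bu\|_{L^2H^1_\kappa}+\kappa^{-2}d^2\|\bu\|_{L^\infty H^1_\kappa}.
\end{aligned}
\end{equation}
The factor $\beta$ compensates for lift-up. The total functional is
\[
 E(T):=\sum_\xi\kappa\,Y(\xi),\qquad Y(\xi):=r\,X(\xi).
\]

\subsection{Key estimates and proof of the main results}

The first two propositions close the estimate for $E$.

\begin{Prop}\label{prop:lin}
Every mode of a solution of \eqref{eq:lin} satisfies
\[
 X(\xi)\lesssim\Lg^{1/2}\Big(\|u(0)\|_{H^1_\kappa}+\frac1{\nu^{1/2}\kappa}\|m\bff\|_{L^2L^2}\Big).
\]
\end{Prop}

\begin{Prop}\label{prop:bil}
Let $u_1,u_2$ be the modes of $u$ at $\xi_1,\xi_2$. Let $\xi=\xi_1+\xi_2$ and
\[
 f=u_1^2\,\pa_yu_2+i\ell_2\,u_1^3\,u_2+ik_2\,u^1_1\,u_2 .
\]
With subscripts referring to $\xi_1,\xi_2$, and unmarked parameters to $\xi$,
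\begin{equation}\label{eq:bil}
 r\|m\bff\|_{L^2L^2}\lesssim\Lg^{1/2}\nu^{-1}\kappa_1\kappa_2Y_1Y_2 .
\end{equation}
\end{Prop}

The next three propositions are the three parts of the instability.

\begin{Prop}\label{prop:flux}
There are an absolute constant $C_1$ and a function $q_*$, with $q_*(0)=0$ and $q_*-\frac43\in H^1(0,\infty)$, such that the following holds. Fix $M,\ell_0>0$, $N\ge2$ and $0<\theta<1/C_1$, and let $T=\theta\log(1/\nu)$. For small $\nu$ there are a period $\Lambda\in(2\pi/\ell_0)\mathbb N$ and a cell datum with
\[
 \|U(0)\|_{A^N}\le\nu^{3/2-C_1\theta},
\]
whose free solution has flux $Q(t)=\nu q(\nu t)$, where
\begin{equation}\label{eq:qclose}
 q(0)=0,\qquad \|q-Mq_*\|_{H^1(0,T)}\to0\quad\text{as }\nu\to0 .
\end{equation}
\end{Prop}

\begin{Prop}\label{prop:cross}
For every $\theta>0$ there are $M,\ell_0,c>0$ and a cell datum $Z_0$ of period $2\pi/\ell_0$ with the following property. Let $T=\theta\log(1/\nu)$, and let $q$ satisfy \eqref{eq:qclose}. For small $\nu$, the cell solution with flux $\nu q(\nu t)$ and datum $\nu^{3/2}Z_0$ satisfies $\av{|a(t_*)|^2}^{1/2}\ge2c$ at some time $t_*\le T/\nu$.
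\end{Prop}

\begin{Prop}\label{prop:band}
Let $U_{\rm out}$ and $U_{\rm band}$ be cell solutions on $[0,t_*]$ that start from nonzero cell data and have the same period and flux. Assume that $U_{\rm out}$ is free. Then there are a box with $L_1=L_3$ and an admissible datum with
\[
 \|u_{\rm in}\|_{A^N}\le C_N\big(\|U_{\rm out}(0)\|_{A^N}+\|U_{\rm band}(0)\|_{A^N}\big),
\]
such that every Leray--Hopf solution satisfies $\|u^1(t_*)\|_{L^\infty}\ge\frac12\av{|a_{\rm band}(t_*)|^2}^{1/2}$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
On the interval of existence of the strong solution, $E(T)$ is finite and continuous (Appendix \ref{app}), and $E(0)\lesssim\varepsilon$. Apply Proposition \ref{prop:lin} with $f=-u\cdot\nabla u$, multiply by $\kappa r$, and sum over $\xi$. Proposition \ref{prop:bil} gives
\[
 E(T)\le C\Lg^{1/2}\varepsilon+C\Lg\,\nu^{-3/2}E(T)^2 .
\]
For small $c_*$, a continuity argument yields $E(T)\lesssim\Lg^{1/2}\varepsilon$. The bound \eqref{eq:R4} below then gives \eqref{eq:stab}. A bounded strong solution can be continued, so the solution is global.
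\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inst}]
Choose $\theta<1/C_1$ with $C_1\theta<3/2-\gamma$. Take $M,\ell_0,c,Z_0$ from Proposition \ref{prop:cross}. Let $U_{\rm out}$ be the free solution of Proposition \ref{prop:flux}, and let $U_{\rm band}$ be the solution of Proposition \ref{prop:cross} with the same flux. Both are $\Lambda$-periodic. Proposition \ref{prop:band} gives a datum of size at most $C\nu^{3/2-C_1\theta}\le\nu^\gamma$ for which $\|u^1(t_*)\|_{L^\infty}\ge c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Combine the two theorems with weak--strong uniqueness.
\end{proof}

\section{Control of the mean flux}\label{sec:flux}

We prove Proposition \ref{prop:flux}. In the variables $\tau=\nu t$ and $b=\nu B$, a free solution satisfies
\begin{equation}\label{eq:free}
 \pa_\tau B+B\cdot\nabla B-\Delta B+\nabla P=0,\qquad
 \pa_\tau a+B\cdot\nabla a-\Delta a=-B^2 .
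\end{equation}

\subsection{Stokes modes with an imaginary wave number}

Let $\zeta=\ell^2=-\mu^2$. For real $\mu\ge0$ define the continuous arguments
\[
 \vartheta_1(\mu)=\arg(\cos\mu+i\mu\sin\mu),\qquad
 \vartheta_2(\mu)=\arg\Big(\cos\mu+i\frac{\sin\mu}\mu\Big),
\]
with $\vartheta_1(0)=0$ and $\vartheta_2(0)=\pi/4$. Their derivatives are positive multiples of $\mu\pm\sin\mu\cos\mu$, so they are positive for $\mu>0$. Both functions fix the points $j\pi/2$, $j\ge1$, and both are analytic in $\zeta$ near $(-\infty,0]$. Hence
\[
 p_1=\vartheta_1^{-1}(\vartheta_1(\mu)+\pi),\qquad p_2=\vartheta_2^{-1}(\vartheta_2(\mu)+2\pi)
\]
are analytic in $\zeta$ near $(-\infty,0]$ and real for real $\zeta$. They satisfy
\begin{equation}\label{eq:roots}
 p_1\sin p_1\cos\mu=\mu\sin\mu\cos p_1,\qquad
 \sin p_2\cos\mu=p_2\cos p_2\,\frac{\sin\mu}{\mu}.
\end{equation}
Set $v_j=\ee^{(\mu^2-p_j^2)\tau}\Phi_j(y)$, where
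\[
 \Phi_1=\cos p_1\cos\mu y-\cos\mu\cos p_1y,\qquad
 \Phi_2=\frac{\sin p_2\sin\mu y-\sin\mu\sin p_2y}{\mu}.
\]
By \eqref{eq:roots}, $\Phi_j=\Phi_j'=0$ at $y=\pm1$. Also $(\pa_\tau-\pa_y^2+\zeta)(\pa_y^2-\zeta)v_j=0$. Thus, for small real $\ell>0$, the field
\begin{equation}\label{eq:mode}
 \big(v_j\cos\ell z,\ -\ell^{-1}\pa_yv_j\sin\ell z\big)
\end{equation}
is a real solution of the no-slip Stokes equations. The function $v_1$ is even in $y$, and $v_2$ is odd.

Define the streaks $a_j$ and the mean flow $\bar a$ by
\begin{equation}\label{eq:abar}
 (\pa_\tau-\pa_y^2+\zeta)a_j=-v_j,\qquad
 (\pa_\tau-\pa_y^2)\bar a=-\tfrac12\pa_y(v_1a_2+v_2a_1),
\end{equation}
with zero initial and boundary values. Let $F(\zeta)$ be the function $\tau\mapsto\frac12\int_{-1}^1\bar a\,dy$.

\begin{Lem}\label{lem:steady}
There are $\zeta_*<0$ and a real number $F_\infty\ne0$ such that $F(\zeta_*)-F_\infty\in H^1(0,\infty)$.
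\end{Lem}

\begin{proof}
At $\mu=5\pi/2$ we have $p_1=7\pi/2$, and $2\mu^2-p_1^2=\pi^2/4$. At $\mu=3\pi$ we have $p_1=4\pi$, and $2\mu^2-p_1^2=2\pi^2$. Fix $\mu\in(5\pi/2,3\pi)$ with
\[
 2\mu^2-p_1^2=\pi^2 ,
\]
and put $\zeta_*=-\mu^2$. Then $p_1\in(7\pi/2,4\pi)$, $p_2\in(9\pi/2,5\pi)$ and $v_1=\ee^{(\pi^2-\mu^2)\tau}\Phi_1$.

The streak $a_1$ is $O(\ee^{(\mu^2-\pi^2/4)\tau})$ in $H^1$. Since $p_2^2>18\pi^2>2\mu^2$, the product $v_2a_1$ decays exponentially in $H^1$. For the other product, Duhamel's formula gives
\[
 v_1a_2=-\Phi_1\int_0^\tau\ee^{(\pi^2-p_2^2)s}\,\ee^{(\tau-s)(\pa_y^2+\pi^2)}\Phi_2\,ds .
\]
On odd functions the lowest Dirichlet mode is $\sin\pi y$. Hence $v_1a_2$ converges exponentially in $H^1$ to
\[
 J=-\frac{I_2}{p_2^2-\pi^2}\,\Phi_1\sin\pi y,\qquad I_2:=\int_{-1}^1\Phi_2\sin\pi y\,dy .
\]
It follows that $F(\zeta_*)-F_\infty\in H^1(0,\infty)$, where $F_\infty$ is the mean of the solution of $\bar a''=J'/2$, $\bar a(\pm1)=0$. Testing with $1-y^2$ gives $F_\infty=-\frac14\int yJ\,dy$. It remains to show that $I_2$ and $I_1:=\int y\Phi_1\sin\pi y\,dy$ are not zero.

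Write $R(s)=(s^2-\pi^2)^{-1}$. We use $\int_{-1}^1\sin sy\,\sin\pi y\,dy=-2\pi R(s)\sin s$ and its derivative in $s$. First,
\[
 I_2=-\frac{2\pi\sin\mu\sin p_2}{\mu}\big(R(\mu)-R(p_2)\big)\ne0 .
\]
Second, $t:=\mu\tan\mu=p_1\tan p_1$ is negative, and so
\[
 I_1=2\pi\cos\mu\cos p_1\big(R(\mu)-R(p_1)\big)\big(2t(R(\mu)+R(p_1))-1\big)\ne0 . \qedhere
\]
\end{proof}

\subsection{Extrapolation from real wave numbers}

Fix an open rectangle $\mathcal U$, symmetric about the real axis and containing $[\zeta_*,0]$, such that $p_1,p_2$ are analytic near $\overline{\mathcal U}$. Fix $\bar\ell>0$ with $4\bar\ell^2\in\mathcal U$. By \eqref{eq:abar}, $F$ is holomorphic with values in $H^1(0,T)$, and
\begin{equation}\label{eq:Fbound}
 \sup_{\zeta\in\mathcal U}\|F(\zeta)\|_{H^1(0,T)}\le C\ee^{CT}.
\end{equation}

\begin{Lem}\label{lem:extra}
There are absolute constants $C$ and $\varrho<1$ with the following property. Given $\ell_0>0$, for all large $n$ there are a period $\Lambda\in(2\pi/\ell_0)\mathbb N$ with $1\le\Lambda\le Cn$, distinct wave numbers $\ell_1,\dots,\ell_n\in(2\pi/\Lambda)\mathbb N\cap[\bar\ell/2,2\bar\ell]$, and real numbers $\rho_j$ with $\sum|\rho_j|\le C^n$, such that for all $T$
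\[
 \Big\|F(\zeta_*)-\sum_{j=1}^n\rho_jF(\ell_j^2)\Big\|_{H^1(0,T)}\le C\varrho^n\ee^{CT}.
\]
\end{Lem}

\begin{proof}
Let $w$ map $\mathcal U$ conformally onto the unit disc, with $w(\bar\ell^2)=0$ and $w$ real on the real axis. Put $w_*=w(\zeta_*)$, and fix $e>0$ with $|w_*|+e<1-2e$. Choose $\Lambda\in(2\pi/\ell_0)\mathbb N$ between $Kn$ and $2Kn$. Let the $\ell_j$ be the $n$ multiples of $2\pi/\Lambda$ closest to $\bar\ell$. For a large absolute $K$, the points $w_j=w(\ell_j^2)$ satisfy $|w_j|\le e$ and $|w_i-w_j|\ge c|i-j|/n$. The Lagrange weights therefore obey
\[
 \rho_j:=\prod_{i\ne j}\frac{w_*-w_i}{w_j-w_i},\qquad
 |\rho_j|\le\frac{(Cn)^{n-1}}{(j-1)!\,(n-j)!}\le C^n .
\]
By Hermite's formula, the interpolation error is
\[
 \frac1{2\pi i}\int_{|s|=1-e}\frac{F(w^{-1}(s))}{s-w_*}\prod_{j=1}^n\frac{w_*-w_j}{s-w_j}\,ds .
\]
Now use \eqref{eq:Fbound} and take $\varrho=(|w_*|+e)/(1-2e)$.
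\end{proof}

\subsection{Superposition of rolls}

\begin{proof}[Proof of Proposition \ref{prop:flux}]
Let $q_*=4F(\zeta_*)/(3F_\infty)$. Apply Lemma \ref{lem:extra} with $n=\lceil C'T\rceil$, where the absolute constant $C'$ is so large that the error tends to zero. Choose $c_j\ge0$ and signs $\sigma_j$ with
\[
 \sigma_jc_j^2=\frac{4M\nu\rho_j}{3F_\infty}.
\]
Let $B_{\rm lin}$ be the combination of the Stokes solutions \eqref{eq:mode} with
\[
 B_{\rm lin}^2=\sum_jc_j\,(v_1+\sigma_jv_2)\big|_{\zeta=\ell_j^2}\cos\ell_jz .
\]
Take $B(0)=B_{\rm lin}(0)$ and $a(0)=0$. For small $\nu$ and an absolute $C_2$, both $\|B(0)\|_{A^N}$ and $\|B(0)\|_{H^1}$ are at most $\epsilon:=\nu^{1/2-C_2\theta}$. Set $C_1=7C_2$. Since $b=\nu B$, the datum has the stated size.

Let $a_{\rm lin}$ solve $(\pa_\tau-\Delta)a_{\rm lin}=-B_{\rm lin}^2$ with zero data. The Poincar\'e inequality in $y$ makes the small-data estimates for \eqref{eq:free} uniform in $T$ and in $\Lambda\ge1$. In $H^1_\tau L^2\cap L^2_\tau H^2$ they give
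\[
 (a,B)=O(\epsilon),\qquad (a-a_{\rm lin},B-B_{\rm lin})=O(\epsilon^2).
\]
The reflection $z\mapsto-z$ shows that $\av{B^3}=0$, so $q=\nu^{-1}\av a$. Denote the average in $z$ by a subscript $0$. Since $B^2_0=0$,
\[
 (\pa_\tau-\pa_y^2)a_0=-\pa_y(B^2a)_0
 =-\frac12\sum_jc_j^2\,\pa_y\big[(v_1+\sigma_jv_2)(a_1+\sigma_ja_2)\big]_{\zeta=\ell_j^2}+O_{L^2L^2}(\epsilon^3).
\]
The products $v_1a_1$ and $v_2a_2$ are even in $y$. They give odd sources, which do not contribute to $\av a$. Therefore
\[
 q=\frac{4M}{3F_\infty}\sum_j\rho_jF(\ell_j^2)+O_{H^1(0,T)}(\nu^{-1}\epsilon^3).
\]
The last error is $O(\nu^{1/2-3/7})$, and \eqref{eq:qclose} follows from Lemma \ref{lem:extra}.
\end{proof}

\section{Instability of the spanwise flow}\label{sec:cross}

We use the following consequence of a theorem of Grenier, Guo and Nguyen \cite[Theorem 1.1]{GGN}. For all large $M$ there is a wave number $\ell_0>0$ at which the two-dimensional no-slip Navier--Stokes equations with viscosity $1/M$, linearized at the profile $1-y^2$, have an eigenvalue with real part at least $cM^{-1/2}$. Equivalently, with viscosity $1$ and profile $M(1-y^2)$, there is an eigenvalue with real part $\gamma_M\ge cM^{1/2}$. Only the fact that $\gamma_M\to\infty$ is needed.

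\begin{proof}[Proof of Proposition \ref{prop:cross}]
Fix $M$ with $\gamma_M\ge2/\theta$, and work on the cell of period $2\pi/\ell_0$. Constants may depend on $M$ but not on $\nu$. We write $\|\cdot\|$ for the $L^2$ norm.

\emph{Step 1: a symmetry class.} The eigenvalue problem commutes with $y\mapsto-y$, so we may take an unstable eigenfunction whose wall-normal velocity is even or odd in $y$. Let $z_0=\pi/\ell_0$ in the first case and $z_0=0$ in the second. In this proof, even and odd refer to the map $(y,z)\mapsto(-y,z+z_0)$. The eigenfunction has odd $B^2$ and even $B^3$.

Let $(A,B)$ solve
\begin{equation}\label{eq:red}
\begin{gathered}
 \pa_\tau A+B\cdot\nabla A-\Delta A=g(\tau),\qquad
 \pa_\tau B+B\cdot\nabla B-\Delta B+\nabla P=g(\tau)e_3,\\
 \nabla\cdot B=0,\qquad \av{A+B^3}=q(\tau),
\end{gathered}
\end{equation}
with no-slip conditions, $A$ and $B^3$ even, and $B^2$ odd. This symmetry is preserved by uniqueness. Let $S$ solve
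\begin{equation}\label{eq:S}
 \pa_\tau S+B\cdot\nabla S-\Delta S=-B^2
\end{equation}
with zero initial and boundary values. Then $S$ is odd, so $\av S=0$. Consequently $(a,b)=(S+\nu A,\nu B)$ solves \eqref{eq:cell} with $G=\nu^2g$ and flux $\nu q(\nu t)$.

\emph{Step 2: the parallel flow.} System \eqref{eq:red} has the solution $A=B^3=W(\tau,y)$, $B^2=0$, where
\[
 \pa_\tau W-\pa_y^2W=g(\tau),\qquad 2\av W=q,\qquad W|_{y=\pm1}=0,\qquad W|_{\tau=0}=0 .
\]
Subtracting $\frac34q(1-y^2)$ leaves a heat equation with a homogeneous constraint, which is exponentially stable. Hence $\|W\|_{L^\infty H^1}\le C\|q\|_{H^1(0,T)}$, uniformly in $T$. Let $W_*$ correspond to $Mq_*$, and put $W_\infty=M(1-y^2)$. The same argument gives
\begin{equation}\label{eq:W}
 \sup_{\tau\le T}\|W-W_*\|_{H^1}\to0\quad(\nu\to0),\qquad
 \|W_*(\tau)-W_\infty\|_{H^1}\to0\quad(\tau\to\infty).
\end{equation}

Let $Z=(A-W,B^2,B^3-W)$. It lies in the space $\mathcal H$ of symmetric solenoidal $L^2$ fields with $\av{Z^1+Z^3}=0$. Let $\mathcal L$ be the linearization of \eqref{eq:red} at $W_\infty$. It is sectorial on $\mathcal H$ and has compact resolvent. On each nonzero Fourier mode in $z$ it is triangular. Its roll block is the linearization at Poiseuille flow, and its other diagonal block is dissipative. So $\mathcal L$ has an eigenvalue with real part $\gamma_M$.

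Choose $\gamma'\in(\gamma_M/2,\gamma_M)$ so that no eigenvalue has real part $\gamma'$. Let $\Pi\neq0$ be the finite-rank spectral projection onto the eigenvalues with larger real part. The subspace $\{Z^2=0\}$ is invariant, and $\mathcal L$ is dissipative on it. Hence
\begin{equation}\label{eq:Pi}
 Z^2=0\quad\Longrightarrow\quad\Pi Z=0 .
\end{equation}

\emph{Step 3: an invariant cone.} We follow the usual cone argument for linearized instability \cite{Hen}. Fix $\tau_1$ so large that, with $\Gamma=\ee^{\gamma'\tau_1}$,
\[
 \|\ee^{\tau_1\mathcal L}Z\|\ge2\Gamma\|Z\|\ \text{ on }\operatorname{ran}\Pi,\qquad
 \|\ee^{\tau_1\mathcal L}Z\|\le\tfrac12\Gamma\|Z\|\ \text{ on }\ker\Pi .
\]
Suppose that $\|Z(\tau)\|\le e_0\le1$ and that $\|W-W_\infty\|_{H^1}\le e_0$ on $I=[\tau,\tau+\tau_1]$. The energy estimate and Ladyzhenskaya's inequality give
\begin{equation}\label{eq:step}
 \|Z\|_{L^\infty(I;L^2)\cap L^2(I;H^1)}\le C\|Z(\tau)\|,\qquad
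 \|Z(\tau+\tau_1)-\ee^{\tau_1\mathcal L}Z(\tau)\|\le Ce_0\|Z(\tau)\| .
\end{equation}
Fix $e_0$ small. Then such a step preserves the open cone $\mathcal K=\{\|(1-\Pi)Z\|<\|\Pi Z\|\}$, and in this cone it multiplies $\|\Pi Z\|$ by at least $\Gamma$. By \eqref{eq:W}, there is a fixed $\tau_0$ such that the condition on $W$ holds on $[\tau_0,T]$ for small $\nu$.

\emph{Step 4: the seed.} Let $\mathcal S$ be the solution operator, from time $0$ to time $\tau_0$, of the linearization at $W_*$. This equation is a Stokes equation with a perturbation that is bounded from $H^1_0$ to $L^2$, and so is its adjoint. Backward uniqueness \cite{BT} holds for the adjoint equation, so $\mathcal S$ has dense range in $\mathcal H$. Symmetric cell data are dense in $\mathcal H$. We may therefore fix one, $Z_0$, with $\mathcal SZ_0\in\mathcal K$.

Take $Z(0)=\nu^{1/2}Z_0$, which corresponds to $U(0)=\nu^{3/2}Z_0$. By \eqref{eq:W}, $\nu^{-1/2}Z(\tau_0)\to\mathcal SZ_0$. Hence $Z(\tau_0)\in\mathcal K$ for small $\nu$. By Step 3, there is a first time $\tau_*\in\tau_0+\tau_1\mathbb N$ at which $\|Z\|>e_0$, and
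\[
 \tau_*\le\gamma_M^{-1}\log(1/\nu)+C\le T,\qquad \|\Pi Z(\tau_*)\|\ge e_0/2 .
\]

\emph{Step 5: the streak.} Let $I_*=[\tau_*-\tau_1,\tau_*]$. We claim that $\sup_{I_*}\|S\|$ is bounded below as $\nu\to0$. Suppose that it tends to zero along a sequence, and translate $I_*$ to a fixed interval. By \eqref{eq:step} and the equation, a subsequence of $Z$ converges weakly in $L^2$, uniformly in time. By \eqref{eq:S},
\[
 Z^2=B^2=-\pa_\tau S-\nabla\cdot(BS)+\Delta S\longrightarrow0
\]
in distributions. The limit is weakly continuous in time, so its second component vanishes at the final time. Since $\Pi$ has finite rank, \eqref{eq:Pi} gives $\Pi Z(\tau_*)\to0$, a contradiction. Finally $A$ is bounded in $L^2$ on $I_*$, so $a=S+\nu A$ has the required lower bound.
\end{proof}

\section{Nonlinear interaction estimates}\label{sec:nonlin}

\subsection{Velocity bounds}

For a scalar $g$ that vanishes on the walls, put
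\[
 [g]_\xi:=\|g\|_{L^\infty L^2}+\nu^{1/2}\|g\|_{L^2H^1_\kappa}+H^{1/2}\|m_\xi g\|_{L^2L^2}.
\]
Note that $\|g\|_{L^2L^\infty}\lesssim\nu^{-1/2}[g]_\xi$.

\begin{Lem}\label{lem:rec}
Each mode satisfies
\begin{align}
 [u^2]_\xi+[u^3]_\xi&\lesssim Y/r,\qquad [u^1]_\xi\lesssim rY/h,\label{eq:R1}\\
 \|u^2\|_{L^\infty L^\infty}+H^{1/2}\|u^2\|_{L^2L^\infty}&\lesssim\kappa^{1/2}Y,\label{eq:R2}\\
 \|u^1\|_{L^\infty H^1_\kappa}&\lesssim Y/\nu\qquad\text{if }H\le1,\label{eq:R3}\\
 \|u\|_{L^\infty L^\infty}&\lesssim\kappa Y/\nu .\label{eq:R4}
\end{align}
\end{Lem}

\begin{proof}
The first line is contained in \eqref{eq:Z}. The second follows from
\[
 \alpha\|\varphi\|_{L^\infty}\lesssim\alpha\kappa^{-1/2}\|\varphi\|_{H^1_\kappa}\le\kappa^{1/2}r^2\|\varphi\|_{H^1_\kappa}.
\]
If $H\le1$, then $\|u^1\|_{L^\infty H^1_\kappa}\le\kappa^2d^{-2}rY/H=drY/\nu$. Finally, interpolation gives $\|\bu\|_{L^\infty L^\infty}\lesssim\kappa d^{-1}Y/r\lesssim\kappa\nu^{-5/6}Y$. Since $\beta\simeq1$ when $H\ge1$, this and \eqref{eq:R3} imply \eqref{eq:R4}.
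\end{proof}

\subsection{Streak--wave interactions}

The weight $m$ enters through the next lemma.

\begin{Lem}\label{lem:streak}
Let $\{i,j\}=\{1,2\}$ and $\xi=\xi_1+\xi_2$. Then
\[
 \|m_\xi(u^1_j\,g)\|_{L^2L^2}\lesssim\Lg^{1/2}\nu^{-1}h_i^{-1/2}\,Y_j\,[g]_{\xi_i}.
\]
\end{Lem}

\begin{proof}
By \eqref{eq:R1}, we always have
\begin{equation}\label{eq:plain}
 \|u^1_jg\|_{L^2L^2}\le\|u^1_j\|_{L^\infty L^2}\|g\|_{L^2L^\infty}\lesssim\nu^{-1/2}h_j^{-1}Y_j[g]_{\xi_i}.
\end{equation}
This suffices if $H_j\ge1$. Assume from now on that $H_j\le1$.

Suppose first that $|k_i|\le2|k_j|$. Then $H_i\le2\kappa_jH_j+\nu\kappa_i^2$. If the first term is the larger, then $\nu H_i\lesssim H_j^2$, and \eqref{eq:plain} again suffices. Otherwise $\|g\|_{L^2L^2}\lesssim H_i^{-1/2}[g]_{\xi_i}$, and we bound $u_j^1$ in $L^\infty L^\infty$ by \eqref{eq:R3}.

Suppose now that $|k_i|>2|k_j|$. Then $k$ and $k_i$ have the same sign, and $\delta\simeq\delta_i$. Since $\kappa\le\kappa_i\kappa_j$ and $\kappa_i\delta_i\ge\nu^{1/3}$, definition \eqref{eq:m} gives
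\[
 m_\xi(\eta)\lesssim m_{\xi_i}(\eta-s)\big(\kappa_j+\min\{|s|,\nu^{-1/3}\}\big)^{1/2}.
\]
By the Cauchy--Schwarz inequality,
\[
 \int|\widehat{u^1_j}(s)|\big(\kappa_j+\min\{|s|,\nu^{-1/3}\}\big)^{1/2}ds\lesssim\Lg^{1/2}\|u^1_j\|_{H^1_{\kappa_j}} .
\]
Young's inequality bounds the left side of the lemma by $\Lg^{1/2}\|u^1_j\|_{L^\infty H^1_{\kappa_j}}\|m_{\xi_i}g\|_{L^2L^2}$. Now use \eqref{eq:R3}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bil}}

Let $\underline\kappa=\min(\kappa_1,\kappa_2)$. We have $\kappa_i\le\underline\kappa\,\kappa$ for $i=1,2$, and $\xi\mapsto\alpha/\kappa$ is subadditive. Hence
\begin{equation}\label{eq:sub}
 h\lesssim\underline\kappa\,(h_1+h_2),\qquad r_2\le r+r_1 .
\end{equation}
Below we omit the common factor $Y_1Y_2$, and we use \eqref{eq:param} freely.

\emph{Step 1: the components $f^2$ and $f^3$.} Their weight in \eqref{eq:bil} is at most $r\lesssim1$. Let $g$ be $u_2^2$ or $u_2^3$. Lemmas \ref{lem:rec} and \ref{lem:streak} give
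\begin{align*}
 \|u^2_1\pa_yg\|_{L^2L^2}&\le\|u^2_1\|_{L^\infty L^\infty}\|\pa_yg\|_{L^2L^2}
 \lesssim\kappa_1^{1/2}\nu^{-1/2}r_2^{-1}\le\kappa_1\nu^{-1},\\
 \|\ell_2u^3_1g\|_{L^2L^2}&\le\alpha_2\|u^3_1\|_{L^\infty L^2}\|g\|_{L^2L^\infty}
 \lesssim\kappa_2r_2\,r_1^{-1}\nu^{-1/2}\lesssim\kappa_2\nu^{-1},\\
 \|m(k_2u^1_1g)\|_{L^2L^2}&\lesssim\kappa_2h_2\cdot\Lg^{1/2}\nu^{-1}h_2^{-1/2}r_2^{-1}\lesssim\Lg^{1/2}\kappa_2\nu^{-1}.
\end{align*}

\emph{Step 2: the component $f^1$ when $h_1\le h_2$.} Its weight is $\beta r=h/r$. By \eqref{eq:sub}, this is bounded by a multiple of both $\underline\kappa h_2^{1/2}$ and $\underline\kappa h_2/r$. We use the same three pairings, now with $[u^1_2]_{\xi_2}\lesssim r_2/h_2$:
\begin{align*}
 \beta r\|u^2_1\pa_yu^1_2\|_{L^2L^2}&\lesssim\underline\kappa h_2^{1/2}\kappa_1^{1/2}\nu^{-1/2}h_2^{-1}\lesssim\underline\kappa\kappa_1\nu^{-1},\\
 \beta r\|\ell_2u^3_1u^1_2\|_{L^2L^2}&\lesssim\underline\kappa\kappa_2\,\nu^{-1/2}\frac{r_2^3}{r\,r_1}\lesssim\underline\kappa\kappa_2\nu^{-1},\\
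 \beta r\|m(k_2u^1_1u^1_2)\|_{L^2L^2}&\lesssim\underline\kappa h_2^{1/2}\cdot\kappa_2h_2\cdot\Lg^{1/2}\nu^{-1}h_2^{-3/2}=\Lg^{1/2}\underline\kappa\kappa_2\nu^{-1}.
\end{align*}
In the second line we used $r_2/(rr_1)\le1/r+1/r_1\le2\nu^{-1/2}$.

\emph{Step 3: the component $f^1$ when $h_1>h_2$.} Now $H_2<1$, and the weight is bounded by a multiple of both $\underline\kappa h_1^{1/2}$ and $\underline\kappa h_1/r$. We treat $u_2^1$ as the streak. By \eqref{eq:R2}, \eqref{eq:R3} and Lemma \ref{lem:streak} with $j=2$,
\begin{align*}
 \beta r\|u^2_1\pa_yu^1_2\|_{L^2L^2}&\le\beta r\|u^2_1\|_{L^2L^\infty}\|\pa_yu_2^1\|_{L^\infty L^2}\lesssim\underline\kappa\kappa_1\nu^{-1},\\
 \beta r\|m(\ell_2u^3_1u^1_2)\|_{L^2L^2}&\lesssim\Lg^{1/2}\kappa_2\nu^{-1}\,\frac{\beta r\,r_2^2}{h_1^{1/2}r_1},\\
 \beta r\|m(k_2u^1_1u^1_2)\|_{L^2L^2}&\lesssim\underline\kappa h_1^{1/2}\cdot\kappa_2h_2\cdot\Lg^{1/2}\nu^{-1}h_1^{-3/2}\le\Lg^{1/2}\underline\kappa\kappa_2\nu^{-1}.
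\end{align*}
The fraction in the second line is $O(\underline\kappa)$. If $r_1\ge r_2/2$, this follows from $\beta r\lesssim\underline\kappa h_1^{1/2}$. Otherwise $r\ge r_2/2$, and it follows from $\beta r\lesssim\underline\kappa h_1/r$ and $h_1^{1/2}\lesssim r_1$. Since $\underline\kappa\kappa_i\le\kappa_1\kappa_2$, the proof is complete. \qed

\section{Linear estimates}\label{sec:lin}

We prove Proposition \ref{prop:lin}. The case $\xi=0$ is the heat equation. Assume $\xi\ne0$ and, after conjugation, $k\ge0$. Let $K$ be the right side of the proposition, and put $F=(f_\parallel,\frac\alpha\kappa f^2)$. Since $k/\alpha\lesssim\beta\lesssim1$, the vector $\bu$ is a bounded linear function of $(\kappa\varphi,\varphi',\beta\psi)$. Likewise, $(F,\beta f_\perp)$ is a bounded linear function of $\bff$. The main estimate is
\begin{equation}\label{eq:core}
 H^{1/2}\big(\|\varphi\|_{L^2H^1_\kappa}+\beta\|m\psi\|_{L^2L^2}\big)\lesssim K .
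\end{equation}
We write $\|\cdot\|$ for the $L^2$ norm in $y$ or $\eta$.

Two classical facts are used. First, there is an absolute $c_R>0$ such that all eigenvalues of the homogeneous problem \eqref{eq:OS} have real part at most $-c_R\nu$, for all $\xi$ and $\nu$ \cite{Rom}. We take $c_0<c_R/2$. Second, let $A_0(z)=\int_{\ee^{i\pi/6}z}^\infty\operatorname{Ai}(t)\,dt$. There is $\delta_0>0$ such that, for $\im z\le\delta_0$, we have $A_0(z)\neq0$ and
\begin{equation}\label{eq:A0}
 \Big|\frac{A_0'}{A_0}(z)\Big|\lesssim1+|z|^{1/2},\qquad
 \re\frac{A_0'}{A_0}(z)\le-\max\Big\{\frac13,\ c(1+|z|^{1/2})\Big\};
\end{equation}
see \cite{Rom}, \cite[Section 8]{CLWZ} and \cite[Lemma 9.8]{CWZpipe}.

\subsection{The viscous range}

Testing \eqref{eq:OS} with $\varphi$ and $\psi$ gives
\begin{align}
 \frac12\frac d{dt}\big(\|\varphi'\|^2+\alpha^2\|\varphi\|^2\big)+\nu\|\omega\|^2
 &\le\frac k\kappa\|\varphi\|_{H^1_\kappa}^2+\|F\|\,\|\varphi\|_{H^1_\kappa},\label{eq:en1}\\
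 \frac12\frac d{dt}\|\psi\|^2+\nu\big(\|\psi'\|^2+\alpha^2\|\psi\|^2\big)
 &\le\alpha|(\varphi,\psi)_{L^2}|+\|f_\perp\|\,\|\psi\| .\label{eq:en2}
\end{align}
By the boundary conditions, $\|\omega\|\simeq\|(\kappa\varphi,\varphi')\|_{H^1_\kappa}$. Fix a large absolute $C_0$. If $\kappa\delta\ge C_0$, the first term on the right of \eqref{eq:en1} is absorbed, and
\begin{equation}\label{eq:visc}
 \nu^{1/2}\kappa\|\varphi\|_{L^2H^1_\kappa}\lesssim\|\varphi(0)\|_{H^1_\kappa}+(\nu^{1/2}\kappa)^{-1}\|F\|_{L^2L^2}.
\end{equation}

Let $\delta_1$ be a small absolute constant, fixed below. If $\kappa\delta\le C_0$ and $\delta\ge\delta_1$, then $(\alpha,k/\nu)$ lies in a compact set. In the time $\nu t$, the equation for $\varphi$ has a uniformly sectorial generator on $H^1_0$. It has compact resolvent and depends continuously on these parameters, up to $\alpha=0$. Its spectrum lies in $\{\re\le-c_R\}$ for $\alpha>0$, and hence by continuity for $\alpha=0$. So its resolvent is uniformly bounded on $\{\re\ge-c_0\}$, and \eqref{eq:visc} holds again.

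In both cases $H\simeq\nu\kappa^2$ and $m\simeq1$. Estimate \eqref{eq:core} follows from \eqref{eq:visc}, \eqref{eq:en2} and $\beta\alpha\le\kappa H$.

\subsection{The mixing range}

Assume $\kappa\delta\le C_0$ and $\delta\le\delta_1$. Then $H\simeq k/\kappa$ and $d\simeq\kappa\delta$. Extend $f$ by zero after time $T$, and take the Laplace transform at $-c_0\nu-ikc$, with $c\in\R$. Then $D$ becomes $kL_c$, where
\[
 L_c=i(y-c)+\lambda-\delta^3\pa_y^2,\qquad \lambda=\delta^3(\alpha^2-c_0).
\]

\emph{The whole line.} On $\R$, the inverse $\mathcal T=L_c^{-1}$ is given by
\begin{equation}\label{eq:T}
 \widehat{\mathcal Tg}(\eta)=\int_\eta^\infty\ee^{ic(s-\eta)}\mathcal E(\eta,s)\,\widehat g(s)\,ds,\qquad
 \mathcal E(\eta,s)=\exp\Big(-\int_\eta^s(\delta^3t^2+\lambda)\,dt\Big).
\end{equation}
We have $\mathcal E(\eta,s)\lesssim\exp(-c'\delta^3(s-\eta)(\eta^2+s^2+\delta^{-2}))$ for $s\ge\eta$. Hence the integral of $\mathcal E$, or of $\mathcal E^2$, in either variable is $O(\delta^{-1})$. The same bound and Schur's test give
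\begin{equation}\label{eq:schur}
 \int_\eta^\infty\mathcal E^2(\delta^{-1}+|s|)^2ds\lesssim\delta^{-3},\qquad
 \delta\|\mathcal Tg\|+\delta^2\|(\mathcal Tg)'\|+\delta^2\|\mathcal T(g')\|\lesssim\|g\| .
\end{equation}

\emph{Airy layers.} For $y\ge y_0$ put $t=(y-y_0)/\delta$ and $z=(y_0-c-i\lambda)/\delta$. Then $\im z\le\delta_0$ if $\delta_1$ is small. Define
\[
 \Theta(y)=\frac{A_0(z+t)}{A_0(z)},\qquad \chi(y)=\frac{A_0'(z+t)}{A_0'(z)} .
\]
We have $L_c\Theta'=L_c\chi=0$, and \eqref{eq:A0} gives
\begin{equation}\label{eq:layer}
 |\Theta|\le\ee^{-t/3},\qquad|\chi|\lesssim(1+t)\ee^{-t/3}.
\end{equation}
Reflection and conjugation give the corresponding layers on $y\le y_0$. All these layers have $L^2$ norm $O(\delta^{1/2})$.

\begin{Lem}\label{lem:wall}
Let $g$ be supported in $[-1,1]$, and let $w=\mathcal Tg$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $L_c(\varphi''-\alpha^2\varphi)=g$ on $(-1,1)$ and $\varphi=\varphi'=0$ at $\pm1$, then
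\[
 \|\varphi\|_{H^1_\kappa}\lesssim N_1(w):=\big\|(\kappa+|\eta|)^{-1}\widehat w\big\|+\delta\|w\| .
\]
\item If $L_c\psi=g$ on $(-1,1)$ and $\psi(\pm1)=0$, then
\[
 \|m\psi\|\lesssim N_2(w):=\|mw\|+\delta^{1/2}\big(|w(1)|+|w(-1)|\big).
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Both problems have unique solutions, because $c_0<c_R$.

(a) Let $\varphi_0''-\alpha^2\varphi_0=w$ with $\varphi_0(\pm1)=0$. Then $\|\varphi_0\|_{H^1_\kappa}+\delta\|\varphi_0''\|\lesssim N_1(w)$, and so $|\varphi_0'(\pm1)|\lesssim\delta^{-1/2}N_1(w)$. Let $\varphi_-$ solve the same Dirichlet problem with right side $\Theta'$, where $y_0=-1$. Then $\|\varphi_-\|_{H^1_\kappa}\lesssim\|\Theta\|\lesssim\delta^{1/2}$. With $e_\pm=\sinh\alpha(1\pm y)/\sinh2\alpha$, Green's formula gives
\[
 \varphi_-'(-1)=1-\int_{-1}^1\Theta\,|e_-'|\,dy,\qquad
 \varphi_-'(1)=\Theta(1)-\int_{-1}^1\Theta\,e_+'\,dy=O(\delta).
\]
Since $\alpha\delta\le C_0$, we have $e_-\gtrsim1$ on $[-1,-1+\delta]$. By \eqref{eq:layer} and an integration by parts,
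\[
 |\varphi_-'(-1)|\ge\frac1{3\delta}\int_{-1}^1\ee^{-(y+1)/(3\delta)}e_-\,dy\gtrsim1 .
\]
Define $\varphi_+$ in the same way at the other wall. For small $\delta_1$, the matrix of the boundary derivatives of $\varphi_\pm$ has a bounded inverse. Thus $\varphi-\varphi_0$ is a combination of $\varphi_\pm$ with coefficients $O(\delta^{-1/2}N_1(w))$.

(b) Outside $[-1,1]$, $w$ is a square-integrable solution of $L_cw=0$. So it equals $w(\pm1)$ times a layer $\chi$. Inside, $w-\psi$ is a combination of the two inward layers, with coefficients $O(|w(1)|+|w(-1)|)$. Hence $\|w-\psi\|_{L^2(\R)}\lesssim\delta^{1/2}(|w(1)|+|w(-1)|)$.
\end{proof}

\begin{Lem}\label{lem:line}
For every $c\in\R$,
\begin{align}
 N_1\big(\mathcal T(f_\parallel'-i\alpha f^2)\big)&\lesssim(\kappa\delta^3)^{-1/2}\|mF\|,\label{eq:L1}\\
 N_2(\mathcal Tg)&\lesssim(\kappa\delta^3)^{-1/2}\|mg\|,\label{eq:L2}\\
 N_2(\mathcal Tg)&\lesssim\Lg^{1/2}\|g\|_{H^1_\kappa}\qquad\text{for }g\in H^1_0(-1,1).\label{eq:L3}
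\end{align}
If $g$ does not depend on $c$, then
\begin{equation}\label{eq:L4}
 \int_\R N_1(\mathcal Tg)^2dc\lesssim\|g\|^2,\qquad
 \int_\R N_2(\mathcal Tg)^2dc\lesssim\Lg\|g\|_{H^1_\kappa(\R)}^2 .
\end{equation}
\end{Lem}

\begin{proof}
In each case $w$ denotes the function to which $N_1$ or $N_2$ is applied.

\emph{Proof of \eqref{eq:L1}.} By \eqref{eq:schur} and \eqref{eq:m}, $\delta\|w\|\lesssim\delta^{-1}\|F\|\lesssim(\kappa\delta^3)^{-1/2}\|mF\|$. Next, \eqref{eq:T} gives
\[
 |\widehat w(\eta)|^2\lesssim\|mF\|^2\int_\eta^\infty\mathcal E^2(\kappa+|s|)^2m(s)^{-2}ds .
\]
For $s\ge\eta$, the function $m(s)^{-2}-1$ vanishes unless $s\in[\eta,0]$, and it is at most $\min(|\eta|,\delta^{-1})/\kappa$. By \eqref{eq:schur}, the integral is therefore at most a multiple of
\[
 \delta^{-3}+\kappa^{-1}\min\{\kappa+|\eta|,\ \delta^{-1}\}^4 .
\]
Divide by $(\kappa+|\eta|)^2$ and integrate in $\eta$. The result is $O(\kappa^{-1}\delta^{-3})$.

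\emph{Proof of \eqref{eq:L2}.} By \eqref{eq:schur} and $\|w\|_{L^\infty}^2\lesssim\|w\|\|w'\|$, we have $N_2(w)\lesssim\delta^{-1}\|g\|$. Now use \eqref{eq:m}.

\emph{Proof of \eqref{eq:L3}.} Split $g=g_{\rm lo}+g_{\rm hi}$ at the frequency $|\eta|=\delta^{-1}$. Then $\|\mathcal Tg_{\rm hi}\|\lesssim\|g'\|$. The transform of $\mathcal Tg_{\rm lo}$ vanishes for $\eta>\delta^{-1}$, and
\[
 |\widehat{\mathcal Tg_{\rm lo}}(\eta)|\lesssim(\kappa+\eta_+)^{-1/2}\|g\|_{H^1_\kappa},\qquad
 \|\mathcal Tg_{\rm lo}\|\lesssim\delta^{-1/2}\|\widehat g\|_{L^1}\lesssim(\kappa\delta)^{-1/2}\|g\|_{H^1_\kappa}.
\]
Use the first bound for $|\eta|\le\delta^{-1}$. Use the second for $\eta<-\delta^{-1}$, where $m^2\le\kappa\delta$. This gives $\|mw\|\lesssim\Lg^{1/2}\|g\|_{H^1_\kappa}$. For $y_0=\pm1$,
\begin{equation}\label{eq:trace}
 w(y_0)=\frac1{2\pi}\int\widehat g(s)\ee^{isy_0}J(s)\,ds,\qquad
 J(s)=\int_0^\infty\ee^{i(c-y_0)t}\mathcal E(s-t,s)\,dt .
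\end{equation}
The bound on $\mathcal E$ gives $|J|\lesssim\delta^{-1}$ and $|J'|\lesssim1$. Since $g(y_0)=0$, we may replace $J(s)$ by $J(s)-J(0)$. Hence
\[
 |w(y_0)|\lesssim\int|\widehat g(s)|\min(|s|,\delta^{-1})\,ds\lesssim\delta^{-1/2}\|g'\| .
\]

\emph{Proof of \eqref{eq:L4}.} Plancherel's theorem in $c$ gives
\[
 \int|\widehat w(\eta)|^2dc=2\pi\int_\eta^\infty\mathcal E^2|\widehat g(s)|^2ds .
\]
This is $O(\|g\|^2)$, and its integral in $\eta$ is $O(\delta^{-1}\|g\|^2)$. The first estimate follows. Splitting at $\eta=0$ and $\eta=-\delta^{-1}$ shows that $\int_{-\infty}^sm^2\mathcal E^2d\eta\lesssim|s|+\kappa\Lg$, which bounds $\int\|mw\|^2dc$. Finally, Plancherel's theorem in \eqref{eq:trace} gives $\int|w(y_0)|^2dc\lesssim\delta^{-1}\|\widehat g\|_{L^1}^2$.
\end{proof}

We can now prove \eqref{eq:core} in the mixing range. The transformed equations are
\[
 kL_c\omega=f_\parallel'-i\alpha f^2+\omega(0),\qquad kL_c\psi=f_\perp+i\ell\varphi+\psi(0).
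\]
Note that $H^{1/2}k^{-1}(\kappa\delta^3)^{-1/2}\simeq(\nu^{1/2}\kappa)^{-1}$ and $\beta\alpha/k\lesssim1$. Lemmas \ref{lem:wall} and \ref{lem:line} and Plancherel's theorem in time therefore give
\begin{align*}
 H^{1/2}\|\varphi\|_{L^2H^1_\kappa}&\lesssim\|\omega(0)\|+(\nu^{1/2}\kappa)^{-1}\|mF\|_{L^2L^2}\lesssim\Lg^{-1/2}K,\\
 H^{1/2}\beta\|m\psi\|_{L^2L^2}&\lesssim\Lg^{1/2}\big(\|\psi(0)\|_{H^1_\kappa}+H^{1/2}\|\varphi\|_{L^2H^1_\kappa}\big)
 +(\nu^{1/2}\kappa)^{-1}\beta\|mf_\perp\|_{L^2L^2}\lesssim K .
\end{align*}

\subsection{Energy estimates}

It remains to bound the last three terms of \eqref{eq:Z}, in all ranges. Since $\nu^{1/2}\kappa=d^{3/2}H^{1/2}$, estimates \eqref{eq:m} and \eqref{eq:core} give
\begin{equation}\label{eq:unweighted}
 \|\varphi\|_{L^2H^1_\kappa}+\beta\|\psi\|_{L^2L^2}\lesssim(Hd)^{-1/2}K,\qquad
 \|\bff\|_{L^2L^2}\lesssim dH^{1/2}K .
\end{equation}
Also $m^{-1}\le1+|\eta|/\kappa$, so
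\[
 \beta^2\alpha|(\varphi,\psi)_{L^2}|\le\beta\alpha\|m^{-1}\varphi\|\,\beta\|m\psi\|\lesssim H\|\varphi\|_{H^1_\kappa}\,\beta\|m\psi\| .
\]
Add \eqref{eq:en1} to $\beta^2$ times \eqref{eq:en2}, and integrate with the time weight. The derivative of the weight is absorbed by the dissipation. Each term on the right is $O(K^2)$, by \eqref{eq:core} and \eqref{eq:unweighted}. Thus $\|\bu\|_{L^\infty L^2}+\nu^{1/2}\|\bu\|_{L^2H^1_\kappa}\lesssim K$.

Finally, test \eqref{eq:OS} with $\pa_t\varphi$ and $\beta^2\pa_t\psi$, and treat transport and lift-up as sources. Since $k\le\kappa H$, we obtain from \eqref{eq:unweighted}
\begin{align*}
 \nu^{1/2}\|\bu\|_{L^\infty H^1_\kappa}
 &\lesssim\nu^{1/2}K+\kappa H\big(\|\varphi\|_{L^2H^1_\kappa}+\beta\|\psi\|_{L^2L^2}\big)+\|\bff\|_{L^2L^2}\\
 &\lesssim\kappa H^{1/2}d^{-1/2}K=\nu^{1/2}\kappa^2d^{-2}K .
\end{align*}
This proves Proposition \ref{prop:lin}. \qed

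\appendix
\section{Local theory and approximation}\label{app}

\subsection{Local theory and the cell problem}

In a fixed box, an admissible datum gives a unique local solution of \eqref{eq:pert} in $C_tH^1\cap L^2_tH^2$. It can be continued as long as it is bounded in $L^\infty$. Horizontal derivatives preserve the boundary condition and the linear part of the equation, so they all lie in the same class. Hence $X(\xi)$ decays faster than any power of $|\xi|$, locally uniformly in $T$. It follows that $E(T)$ is finite and continuous.

\begin{Lem}\label{lem:cell}
Let $Q\in H^1(0,t_*)$, and let $U(0)\in H^1_0$ be solenoidal with flux $Q(0)$. Then \eqref{eq:cell} has a unique solution with
\[
 U\in\mathcal X:=H^1_tL^2\cap L^2_tH^2,\qquad \nabla P\in L^2_tL^2,\qquad G\in L^2_t .
\]
It depends smoothly on $U(0)$ in these spaces. The same holds for \eqref{eq:red}.
\end{Lem}

\begin{proof}
Subtract $\frac32Q(t)(1-y^2)$ from $a$. The result lies in the space of solenoidal $L^2$ fields with $\av{a+b^3}=0$. The orthogonal complement of this space is spanned by gradients and the constant field $(1,0,1)$. Projection therefore removes $P$ and $G$, and leaves a Stokes operator with $H^2$ regularity. The quadratic term conserves energy, and the other terms are affine. The $L^2$ estimate, followed by the $H^1$ estimate with Ladyzhenskaya's inequality, gives a unique global strong solution, as for the two-dimensional Navier--Stokes equations. The nonlinearity is a bounded quadratic map from $\mathcal X$ to $L^2_tL^2$, and the linearized problem is uniquely solvable in $\mathcal X$. Smooth dependence follows from the implicit function theorem.
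\end{proof}

\subsection{Construction of the band}

\begin{proof}[Proof of Proposition \ref{prop:band}]
The viscosity, the time $t_*$ and the two cell solutions are fixed. Constants $C$ may depend on them, but not on the large parameters $R$ and $S$ introduced below.

\emph{Step 1: the approximate solution.} Fix $\phi\in C_c^\infty(-2,2)$ with $0\le\phi\le1$ and $\phi=1$ on $[-1,1]$. Regard $\phi$ as a function of $s\in\R/S\Z$. For each $s$, let $(U,P,G)(s)$ solve \eqref{eq:cell} with the common flux $Q$ and the datum
\[
 (1-\phi(s))U_{\rm out}(0)+\phi(s)U_{\rm band}(0).
\]
We normalize $\av P=0$. By Lemma \ref{lem:cell}, this family is smooth in $s$. It equals $U_{\rm band}$ for $|s|\le1$. For $2\le|s|\le S/2$ it equals $U_{\rm out}$, and $G=0$ there. Hence the mean $\overline G(t)$ of $G$ over $s$ satisfies $\|\overline G\|_{L^2_t}\le C/S$.

Because $Q$ does not depend on $s$, the function $g=-\pa_s(a+b^3)$ has zero mean over the cell. Fix $\rho\in C_c^\infty(-1,1)$ with integral $1$. Put $\widetilde g=\int_{-1}^1g\,dy$ and
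\[
 V^2=\int_{-1}^y(g-\rho\widetilde g)\,dy',\qquad V^3=\rho\,\pa_z^{-1}\widetilde g,\qquad V^1=-V^3 .
\]
Then $V\in\mathcal X$ vanishes on the walls, and $\pa_yV^2+\pa_zV^3=g$. Take $L_1=L_3=RS\in\Lambda\mathbb N$. At $s=(x+z)/R$, define
\[
 u_{\rm app}=U+R^{-1}V,\qquad p_{\rm app}=P-R\int_0^s(G-\overline G)\,ds' .
\]
Both are periodic on $\Omega$. The derivatives $\pa_x$ and $\pa_z$ act as $R^{-1}\pa_s$ and $\pa_z+R^{-1}\pa_s$. Since $V^1+V^3=0$, the field $u_{\rm app}$ is exactly divergence free.

Set $u_{\rm in}=u_{\rm app}(0)$, which is admissible. The Fourier coefficients of $\phi$ are $S^{-1}\widehat\phi(2\pi n/S)$. Their sum, with weight $(1+|n|/S)^N$, is bounded independently of $S$. The corrector contributes $O(R^{-1})$ to the $A^N$ norm. For large $R$, this proves the bound on $\|u_{\rm in}\|_{A^N}$.

\emph{Step 2: the error.} The gradient of the integral term in $p_{\rm app}$ is $-(G-\overline G)(1,0,1)$. Hence $u_{\rm app}$ solves \eqref{eq:pert} with the force
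\[
 \overline G(t)(1,0,1)+R^{-1}\mathcal R .
\]
Every term of $\mathcal R$ contains $V$ or an $s$-derivative of $U$ or $P$. So $\mathcal R$ is supported in $|s|\le2$. It is bounded in $L^2(dt\,dy\,dz\,ds)$, because $U,V$ and their $s$-derivatives are bounded in $\mathcal X$.

Let $\|\cdot\|_{\rm av}$ be the root mean square over $\Omega$. Integrating first in $x$ shows that the mean over $\Omega$ of a function of $(y,z,s)$ is its mean over the cell and over $s$. The force therefore has norm at most $C(S^{-1}+R^{-1}S^{-1/2})$ in $L^2_t(\|\cdot\|_{\rm av})$. Since $H^2\subset L^\infty$ on the cell, $u_{\rm app}$ is bounded in $L^2_tL^\infty$.

Let $u$ be a Leray--Hopf solution with datum $u_{\rm in}$, and put $w=u-u_{\rm app}$. In the relative energy inequality, the terms quadratic in $w$ are bounded by
\[
 \|w\|_{\rm av}^2+\|u_{\rm app}\|_{L^\infty}\|w\|_{\rm av}\|\nabla w\|_{\rm av}.
\]
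Young's and Gr\"onwall's inequalities give
\[
 \|w(t_*)\|_{\rm av}^2\le C(S^{-2}+R^{-2}S^{-1}).
\]
The band $|s|\le1$ is a fraction $2/S$ of $\Omega$. The mean square of $w(t_*)$ over the band is thus at most $C(S^{-1}+R^{-2})$. The root mean square of $u^1_{\rm app}(t_*)$ over the band is $\av{|a_{\rm band}(t_*)|^2}^{1/2}+O(R^{-1})$. Taking $R$ and $S$ large completes the proof.
\end{proof}

\end{document}
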